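# The most occupied site of a critical branching random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V_n$ be the largest number of particles at one site in generation $n$ of a critical branching random walk on $\mathbb Z^2$, conditioned to survive. The best previous bounds, due to Lalley and Zheng, place the order of $V_n$ between $\log n$ and $(\log n)^2$. We prove that, for an explicit constant $\kappa$,
$$V_n=\kappa\Big[(\log n)^2-2\big(1-\log\tfrac43\big)\log n\,\log\log n\Big]+O_{\mathbb P}(\log n).$$
The number $\log\frac43$ comes from the genealogy of three particles at the same site. We also find the exponent of the number of thick sites, and show that $V_n/\log n$ converges to a constant in dimensions $d\ge3$.

## 1. Introduction

Start with one particle at the origin of $\mathbb Z^d$. In each generation, every particle is independently replaced by a random number of children, and each child takes an independent step with law $p$. We assume throughout:

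- the offspring law has mean $1$, variance $\sigma^2>0$, and a finite exponential moment;
- $p$ is symmetric and finitely supported, its support generates $\mathbb Z^d$, and $p(0)>0$.

Let $U_n(x)$ be the number of particles of generation $n$ at $x$. Put
$$|U_n|=\sum_xU_n(x),\qquad V_n=\max_xU_n(x),\qquad \mathbb P^{(n)}=\mathbb P(\,\cdot\mid |U_n|>0).$$

### Previous results

Lalley and Zheng [2] studied $V_n$ for the lazy nearest-neighbour walk. For $d=2$ they proved that
$$c\log n\le V_n\le C(\log n)^2$$
with $\mathbb P^{(n)}$-probability tending to one. For $d\ge3$ they proved $c\log n\le V_n\le C\log n$, partly answering a question of Révész [13].

Bai, Chen and Lin [3] recently found the limit law of the number of particles at a *typical* planar site. For the maximum, they record that the order is known only to lie between $\log n$ and $(\log n)^2$.

Related questions have been answered in other models. Berestycki, Hutchcroft and Jego [4] found the leading order of the thickest points of four-dimensional critical branching Brownian motion, with visits counted over all time. For a single trajectory the analogue is the Erdős–Taylor problem: see [5] for the leading order, [6] for tightness for planar Brownian motion, and [7] for trees.

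### New results

For $d=2$, let $\Sigma$ be the covariance matrix of $p$, and set
$$A=\frac1{2\pi\sqrt{\det\Sigma}},\qquad \kappa=\frac{\sigma^2A}4,\qquad b=2\log\frac43,\qquad v(s)=\kappa\big(s^2-(2-b)s\log s\big).$$
For the walk of [2, 3], $\kappa=5\sigma^2/(16\pi)$.

**Theorem 1.** Let $d=2$. The laws of
$$\frac{V_n-v(\log n)}{\log n}$$
under $\mathbb P^{(n)}$ are tight. In particular, $V_n/(\log n)^2\to\kappa$ in probability.

**Theorem 2.** Let $d=2$ and $0<a<1$. In $\mathbb P^{(n)}$-probability,
$$\frac{\log\#\{x:U_n(x)\ge a\kappa(\log n)^2\}}{\log n}\longrightarrow1-a.$$

**Theorem 3.** Let $d\ge3$ and $z_*=\sup\{z\ge0:\sup_{t,x}\mathbb E(1+z)^{U_t(x)}<\infty\}$. Then $0<z_*<\infty$, and $V_n/\log n\to1/\log(1+z_*)$ in $\mathbb P^{(n)}$-probability.

We do not prove convergence in law in Theorem 1.

### Method

Foutel-Rodier and Schertzer [1] bias a population by its $k$-th factorial moment, and compare the tree of the $k$ resulting spines with a coalescent point process whose branch times are independent and uniform on a logarithmic scale.

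The population of a single site is analogous. The many-to-few formula for two spines gives $\kappa$, and the first correction to independent branch times, which appears at three spines, gives $b$ (Section 2). Moments of fixed order, as used by Fleischman [14], are too coarse for the maximum. We therefore bias by $(1+z)^{U_n(x)}=\sum_kz^k\binom{U_n(x)}k$, which mixes all the $k$-spine measures. Section 3 shows that two and three spines determine this mixture to the accuracy needed. Section 4 proves a ballot theorem under it.

Other ingredients have the following sources. The scale-by-scale expansion is in the spirit of Bricmont, Kupiainen and Lin [9]. Barriers and truncated second moments go back to Bramson [8]. Exponential moments of occupation numbers are used in [2] and [4], and a doubly logarithmic shift in a Laplace transform already appears in [4].

### Notation and standard facts

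Write $p_t$ for the $t$-step law and $Pf=p*f$. For functions on the lattice, write
$$\langle U,f\rangle=\sum_yU(y)f(y),\qquad \langle f\rangle=\sum_yf(y),\qquad f^x=f(\cdot-x).$$
Under $\mathbb P_y$ the initial particle is at $y$. We use three classical results.

1. (Kolmogorov and Yaglom [10].) We have $n\mathbb P(|U_n|>0)\to2/\sigma^2$. Under $\mathbb P^{(n)}$, $|U_n|/n$ converges to an exponential law.
2. ([11, Theorem 5.1].) For $t\ge0$ and adjacent sites $y,y'$,
$$p_t(y)+\sqrt{t+1}\,|p_t(y)-p_t(y')|\le C(t+1)^{-d/2}e^{-c|y|^2/(t+1)}.\tag{1}$$
3. ([12, Theorem 2.1.1].) If $d=2$ and $\bar p_t$ is the centred Gaussian density with covariance $t\Sigma$, then $\sup_y|p_t(y)-\bar p_t(y)|\le Ct^{-2}$. Note that $\bar p_t(0)=A/t$.

Let $\Phi$ be the offspring generating function, and $\Psi(w)=\Phi(1+w)-1$. By conditioning on the first generation, $G_t(y)=\mathbb E_ye^{\langle U_t,f\rangle}-1$ satisfies
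$$G_{t+1}=\Psi(PG_t).\tag{2}$$
In Sections 2–6 we take $d=2$.

## 2. Two and three spines

Define $c_2(t)$ and $c_3(t)$ by the expansion
$$\sum_y\log\mathbb E_ye^{\vartheta U_t(0)}=\vartheta+c_2(t)\vartheta^2+c_3(t)\vartheta^3+\cdots.$$

**Lemma 4.** For some constant $c_0$ and all $t\ge0$,
$$c_2(t)=\kappa\log(t+1)+c_0+O\big(\tfrac1{t+1}\big),\qquad c_3(t)-c_2(t)^2=b\kappa^2\log(t+1)+O(1).$$

*Proof.* Let $M_k=\sum_x\mathbb E\binom{U_t(x)}k$. We sum over the tree spanned by the chosen particles; this is the many-to-few formula. A binary branch point has weight $\sigma^2$. Measuring depths backwards from time $t$, we get
$$M_2=\frac{\sigma^2}2\sum_{k=1}^tp_{2k}(0),\qquad M_3=\frac{\sigma^4}2\sum_{1\le j<k\le t}\sum_yp_j(y)^2p_{2k-j}(y)+\frac{\Phi'''(1)}6\sum_{k=1}^t\langle p_k^3\rangle.$$
The last sum is bounded. Replacing $p_{2k-j}(y)$ by $p_{2k}(0)$ would make the two depths independent, as in a coalescent point process. The discrepancy is
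$$M_3-M_2^2=\frac{\sigma^4}2\sum_{j<k\le t}I_{j,k}+O(1),\qquad I_{j,k}=\sum_yp_j(y)^2\big(p_{2k-j}(y)-p_{2k}(0)\big).$$

Put $h(y)=\bar p_{2k-j}(y)-\bar p_{2k}(0)$. Then $|h(y)|\le C(j+|y|^2)/k^2$ and $|\nabla h(y)|\le C|y|/k^2$. Replacing the bracket in $I_{j,k}$ by $h$, and then $p_j^2$ by $\bar p_j^2$, costs $O(j^{-1}k^{-2})$. Replacing the sum by an integral costs $O(j^{-1/2}k^{-2})$. These errors are summable over $j<k$.

Since $\bar p_j^2=\bar p_{2j}(0)\bar p_{j/2}$,
$$\int\bar p_j^2h=\frac A{2j}\Big(\frac A{2k-j/2}-\frac A{2k}\Big)=\frac{A^2}{4k(4k-j)}.$$
Also $\sum_{j<k}(4k-j)^{-1}=\log\frac43+O(1/k)$. Hence $M_3-M_2^2=b\kappa^2\log(t+1)+O(1)$.

Finally, with $z=e^\vartheta-1$, the defining series equals $z+M_2'z^2+M_3'z^3+\cdots$, where
$$M_2'=M_2-\tfrac12p_{2t}(0),\qquad M_3'=M_3+O\big(\tfrac{1+M_2}{t+1}\big).$$
Substituting for $z$ gives $c_2=M_2'+\frac12$ and $c_3-c_2^2=M_3'-(M_2')^2-\frac1{12}$. Both claims follow. ∎

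## 3. The Laplace functional, scale by scale

Fix a large integer $L$. For integers $1\le i\le j\le L$ and $1\le s\le L$, put
$$T_s=e^{L-s},\qquad t_s=\lfloor T_s\rfloor-1,\qquad \pi_s=p_{t_s},\qquad P_{i,j}=P^{t_i-t_j}.$$
At scale $s$ there are $t_s$ generations left, and $t_L=0$. Define
$$\omega_s(y)=T_s^{-1}e^{-|y|/\sqrt{T_s}},\qquad \|w\|_s=\sup_y\frac{|w(y)|}{\omega_s(y)}.$$
Then $\langle\omega_s\rangle\le C$, $\|\pi_s\|_s\le C$ and $\omega_{s+1}\le e\,\omega_s$. For a function $w$ at scale $s$, write $w^\circ=w-\langle w\rangle\pi_s$. For $s<L$, let
$$\Lambda_s(f)(y)=\log\mathbb E_y\exp\langle U_{t_s-t_{s+1}},f\rangle.$$
No constant in this section depends on $L$, except where stated.

**Lemma 5.**

(a) For $i\le j$ we have $\|P_{i,j}w\|_i\le C\|w\|_j$. If $\langle w\rangle=0$, then $\|P_{i,j}w\|_i\le Ce^{-(j-i)/4}\|w\|_j$.

(b) There is $\epsilon_0>0$ such that $\Lambda_s$ is analytic on $\{\|f\|_\infty<2\epsilon_0/T_s\}$, with $\Lambda_s'(0)=P_{s,s+1}$. If $\|f\|_\infty\le\epsilon_0/T_s$ and $\|w_i\|_{s+1}\le1$ for each $i$, then for all sites $x_1,\dots,x_k$,
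$$\big|\Lambda_s^{(k)}(f)[w_1^{x_1},\dots,w_k^{x_k}]\big|\le C_k\min_i\omega_{s+1}^{x_i}\quad\text{pointwise}.\tag{3}$$

*Proof.* (a) By (1), $P_{i,i+1}\omega_{i+1}\le C\omega_{i+1}$. This settles $j\le i+1$.

Let $j\ge i+2$ and $\|w\|_j\le1$. By (1), $p_{t_i-t_j}(y)\le CT_i^{-1}e^{-2|y|/\sqrt{T_i}}$. Since $\sqrt{T_i/T_j}\ge e>2$, it follows that
$$|P_{i,j}w(y)|\le CT_i^{-1}e^{-2|y|/\sqrt{T_i}}.$$
If $\langle w\rangle=0$, the gradient bound in (1) also gives $|P_{i,j}w|\le CT_i^{-3/2}T_j^{1/2}$. Take the geometric mean of these two bounds.

(b) Near $0\in\mathbb C$ we have $|\Psi'(w)|\le1+C|w|$. For small $\epsilon_0$ and complex $f$ in the stated ball, induction in (2) gives $\|G_t\|_\infty\le8\epsilon_0/T_s$ for all $t\le T_s$. This proves analyticity.

Differentiating (2), and using $(1+C/T_s)^{T_s}\le C$, gives $|\Lambda_s'(f)[w]|\le CP_{s,s+1}|w|$. Cauchy's estimate in the other $k-1$ directions then bounds the left side of (3) by $C_k\omega_{s+1}^{x_1}$. Symmetry of the derivative gives the minimum. ∎

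For $i<L$, set $q_i=\Lambda_i''(0)[\pi_{i+1},\pi_{i+1}]$. Define
$$\varrho_s=\tfrac12\sum_{i=s}^{L-1}P_{s,i}q_i^\circ,\qquad \alpha_i=\tfrac12\langle q_i\rangle,$$
$$\beta_i=\big\langle\Lambda_i''(0)[\pi_{i+1},\varrho_{i+1}]+\tfrac16\Lambda_i'''(0)[\pi_{i+1},\pi_{i+1},\pi_{i+1}]\big\rangle.$$
By Lemma 5, the quantities $\|q_i\|_i$, $\|\varrho_i\|_i$, $|\alpha_i|$ and $|\beta_i|$ are bounded.

A *flow* from scale $j$ is a sequence of real functions with $f_i=\Lambda_i(f_{i+1})$ for $i<j$. Write $m_i=\langle f_i\rangle$, $r_i=f_i^\circ$ and $\nu_i=f_i-P_{i,i+1}f_{i+1}$. Then
$$m_i=m_{i+1}+\langle\nu_i\rangle,\qquad r_s=P_{s,j}r_j+\sum_{i=s}^{j-1}P_{s,i}\nu_i^\circ.\tag{4}$$

To identify $\alpha_i$ and $\beta_i$, consider the flow from $f_L=\vartheta\delta_0$ as $\vartheta\to0$, with $L$ fixed. By (4), $r_i=\vartheta^2\varrho_i+O_L(\vartheta^3)$, and therefore
$$m_i=m_{i+1}+\alpha_im_{i+1}^2+\beta_im_{i+1}^3+O_L(\vartheta^4).$$
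Taking reciprocals and summing gives
$$\frac1{m_s}=\frac1\vartheta-\sum_{i=s}^{L-1}\alpha_i-\vartheta\sum_{i=s}^{L-1}(\beta_i-\alpha_i^2)+O_L(\vartheta^2).$$
On the other hand, $m_s=\vartheta+c_2(t_s)\vartheta^2+c_3(t_s)\vartheta^3+\cdots$. So the two sums equal $c_2(t_s)$ and $c_3(t_s)-c_2(t_s)^2$. Lemma 4 now gives, uniformly in $i$, $s$ and $L$,
$$\alpha_i=\kappa+O(1/T_i),\qquad \sum_{i=s}^{L-1}(\beta_i-\alpha_i^2-b\kappa^2)=O(1).\tag{5}$$

**Proposition 6.** For each $K\ge1$ there are $s_K$ and $C_K$ with the following property. Suppose that $s_K\le j\le L$ and
$$\Big|\frac1{\kappa m_j}-j-b\log j\Big|\le K,\qquad \|r_j\|_j\le\frac Kj.$$
Then the flow from $f_j$ is finite for $s_K\le s\le j$, and
$$\Big|\frac1{\kappa m_s}-s-b\log s\Big|\le C_K,\qquad \|r_s-P_{s,j}r_j\|_s\le\frac{C_K}{s^2}.$$

*Proof.* Constants may depend on $K$, but not on the large number $s_K$. We use downward induction on $s$. Assume that, for $s<i\le j$,
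$$\tfrac12\le\kappa im_i\le2,\qquad \|r_i-P_{i,j}r_j\|_i\le1/i.\tag{6}$$
This holds at $i=j$ when $s_K$ is large.

For $s\le i<j$ we then have $\|f_{i+1}\|_{i+1}\le C/i$. So (3) applies and gives $\|\nu_i\|_i\le C/i^2$. By (4) and Lemma 5(a), for $s\le k\le j$,
$$\|r_k-P_{k,j}r_j\|_k\le Ck^{-2},\qquad \|r_k\|_k\le C\big(k^{-2}+k^{-1}e^{-(j-k)/4}\big).$$
The first of these is the second claim.

Taylor's formula now gives, in the norm $\|\cdot\|_i$,
$$\nu_i=\tfrac12m_{i+1}^2q_i+O\big(i^{-3}+i^{-2}e^{-(j-i)/4}\big).$$
Insert this in (4), and use $|m_{i+1}^2-m_k^2|\le C(i+1-k)k^{-3}$ for $i\ge k$. We obtain
$$\|r_k-m_k^2\varrho_k\|_k\le C\big(k^{-3}+k^{-1}e^{-(j-k)/8}\big).$$
Expanding to third order therefore yields
$$m_i=m_{i+1}+\alpha_im_{i+1}^2+\beta_im_{i+1}^3+O\big(i^{-4}+i^{-2}e^{-(j-i)/8}\big).$$
Taking reciprocals,
$$\frac1{m_i}=\frac1{m_{i+1}}-\alpha_i-(\beta_i-\alpha_i^2)m_{i+1}+O\big(i^{-2}+e^{-(j-i)/8}\big).$$
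Since $\sum_i|m_i-m_{i+1}|\le C$, summation by parts and (5) give
$$\frac1{\kappa m_k}=\frac1{\kappa m_j}-(j-k)-b\sum_{i=k+1}^j\kappa m_i+O(1).$$

Let $y_i=(\kappa m_i)^{-1}-i-b\log i$. By (6), $|\kappa m_i-1/i|\le2(|y_i|+b\log i)/i^2$. Hence $|y_k|\le C+C\sum_{i=k+1}^j|y_i|/i^2$ for $s\le k\le j$. Gronwall's inequality gives $|y_s|\le C$, which is the first claim.

If $s_K$ is large, the two claims imply (6) at $i=s$. This closes the induction. ∎

## 4. A ballot theorem under the biased measure

Fix $a\in(0,1]$. We take a large integer $s_0$, and then $L$ large in terms of $s_0$. Constants $c,C$ depend only on the model and on $a$. Constants $c_*,C_*$ may also depend on $s_0$.

By the local limit theorem, we can fix $C_0$ such that $\pi_s(y)\ge2\kappa/(C_0T_s)$ whenever $T_s$ is large and $|y|\le\sqrt{T_s}$. In this section the process starts from any configuration $\mu$ with
$$|\mu|\le C_0s_0^2T_{s_0}.\tag{7}$$
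For $s_0\le s\le L$, let $Z_s=U_{t_{s_0}-t_s}$ be the configuration at scale $s$, and let $\mathcal F_s$ be the natural filtration.

### The biased measure

Let $(g_s)$ be the flow from
$$g_L=\theta\delta_0,\qquad \theta=\frac1{\kappa(L+b\log L)}.$$
From now on, $m_s$ and $r_s$ refer to this flow. We have $g_s\ge0$. By Proposition 6,
$$\frac1{\kappa m_s}=s+b\log s+O(1),\qquad \|r_s\|_s\le\frac C{s^2},\qquad m_sv(s)=s-2\log s+O(1).\tag{8}$$
For a site $x$, put
$$D_s(x)=\langle Z_s,\pi_s^x\rangle,\qquad Y_s(x)=\langle Z_s,g_s^x\rangle=m_sD_s(x)+\langle Z_s,r_s^x\rangle.$$
Then $D_L(x)=Z_L(x)$, and $e^{Y_s(x)}$ is a martingale with final value $e^{\theta Z_L(x)}$. Let $\mathbb Q_x$ have density $e^{Y_L(x)-Y_{s_0}(x)}$ with respect to $\mathbb P_\mu$. We often omit $x$ from the notation.

Define
$$\tau_s=\frac1s-\frac1{L+s_0},\qquad \ell_s=s^2\tau_s,\qquad \gamma_s=\ell_s^{-9/10}+e^{-(s-s_0)/4}+e^{-(L-s)/4}.$$
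The number $\ell_s$ lies between $\frac12\min(s,L+s_0-s)$ and $\min(s,L+s_0-s)$. In particular $\ell_s\ge s_0/2$. Also $|\ell_{s+1}-\ell_s|\le1$.

Let $\mathcal W_s$ be the set of real functions $w$ with $\langle w\rangle=0$ and $\|w\|_s\le1$.

**Lemma 7.** For $w\in\mathcal W_s$ and $0\le K\le s$,
$$\mathbb Q_x\big(|\langle Z_s,w^x\rangle|>Cs^2\gamma_s\big)\le Ce^{-s^{1/10}},\qquad \mathbb Q_x\big[e^{K|\langle Z_s,w^x\rangle|/s^2}\big]\le Ce^{CK}.$$

*Proof.* Let $(f_i)$ be the flow from $f_s=g_s\pm w/s$. Proposition 6 and (8) give
$$\|f_{s_0}-g_{s_0}\mp P_{s_0,s}w/s\|_{s_0}\le C/s_0^2.$$
By (7), $\langle\mu,\omega_{s_0}^x\rangle\le C_0s_0^2$. Using Lemma 5(a), we get
$$\mathbb Q_x\big[e^{\pm\langle Z_s,w^x\rangle/s}\big]=\exp\langle\mu,(f_{s_0}-g_{s_0})^x\rangle\le C\exp\big(Cse^{-(s-s_0)/4}\big).$$
The first claim follows from Markov's inequality, and the second from Jensen's inequality. ∎

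Put $q_L=0$. Let $\mathcal R_s(x)$ be the event that
$$|\langle Z_s,(w^\circ)^x\rangle|\le C_1s^2\gamma_s\quad\text{for }w=\omega_s\text{ and }w=q_s.$$
For a large constant $C_1$, the event $\mathcal R_{s_0}$ always holds, and
$$\mathbb Q_x(\mathcal R_s^c)\le Ce^{-s^{1/10}}.\tag{9}$$

We measure the distance of $D_s$ below the curve $av(s)$ by
$$\xi_s(x)=\frac{av(s)-D_s(x)}{\kappa s\sqrt{2a\ell_s}}.$$
Call $x$ *admissible at scale $s$* if $\mathcal R_s(x)$ holds and $\xi_s(x)\ge-\ell_s^{-2/5}$. In that case $D_s\le Cs^2$, so by (5),
$$\langle Z_s,\omega_s^x\rangle\le Cs^2,\qquad \langle Z_s,q_s^x\rangle=2\kappa D_s+O(s^2\gamma_s).\tag{10}$$

### One step

Let $s_0\le s<L$. We treat two cases together.

- **Case I.** The site $x$ is admissible at scale $s$. Let $\widehat{\mathbb E}$ be expectation given $\mathcal F_s$, biased by $e^{Y_{s+1}(x)}$. On $\mathcal F_{s+1}$ this is $\mathbb Q_x[\,\cdot\mid\mathcal F_s]$. Put $\chi_s=0$.
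- **Case II.** Both $x$ and $x'$ are admissible at scale $s$. Let $\widehat{\mathbb E}$ be expectation given $\mathcal F_s$, biased by $e^{Y_{s+1}(x)+Y_{s+1}(x')}$. Put $\chi_s=\exp(-|x-x'|/(4\sqrt{T_s}))$.

A prime on a random variable means that it is evaluated at $x'$. Write
$$\ell=\ell_s,\qquad \varepsilon=\frac{\gamma_s+\chi_s}{\sqrt\ell},\qquad \lambda=\sqrt{\frac{\tau_s}{\tau_{s+1}}},\qquad \zeta=\xi_{s+1}-\lambda\xi_s.$$
Then $\varepsilon\ge\ell^{-3/2}$ and $\lambda=1+\frac1{2\ell}+O(\ell^{-2})$.

**Lemma 8.** In both cases,
$$\widehat{\mathbb E}\zeta=O(\varepsilon),\qquad \widehat{\mathbb E}\zeta^2=\frac1\ell+O\big((1+|\xi_s|)\varepsilon\big),\qquad \widehat{\mathbb E}|\zeta|^k\le C_k\ell^{-k/2}.$$
In Case II we also have
$$|\widehat{\operatorname{Cov}}(\zeta,\zeta')|\le C\varepsilon,\qquad \mathbb E\big[e^{Y_{s+1}+Y_{s+1}'}\mid\mathcal F_s\big]\le e^{Y_s+Y_s'+C\chi_s}.$$

*Proof.* Let $f=g_{s+1}^x$ in Case I and $f=g_{s+1}^x+g_{s+1}^{x'}$ in Case II. By the branching property, the joint cumulant of $\langle Z_{s+1},w_1\rangle,\dots,\langle Z_{s+1},w_k\rangle$ under $\widehat{\mathbb E}$ is
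$$\big\langle Z_s,\Lambda_s^{(k)}(f)[w_1,\dots,w_k]\big\rangle.\tag{11}$$
Every site is at distance at least $|x-x'|/2$ from one of $x,x'$. So in Case II,
$$\min(\omega_{s+1}^x,\omega_{s+1}^{x'})\le C\chi_s(\omega_s^x+\omega_s^{x'}).\tag{12}$$

By (3) and (8), pointwise,
$$\Lambda_s'(g_{s+1})[\pi_{s+1}]=\pi_s+m_{s+1}q_s+O(\omega_s/s^2),\qquad \Lambda_s''(f)[\pi_{s+1}^x,\pi_{s+1}^x]=q_s^x+O(\omega_s^x/s).$$
By (3), (10) and (12), adding $g_{s+1}^{x'}$ to the bias changes the mean of $D_{s+1}$ by $O(s\chi_s)$. Hence
$$\widehat{\mathbb E}D_{s+1}=\Big(1+\frac2s\Big)D_s+O\big(s(\gamma_s+\chi_s)\big),\qquad \widehat{\operatorname{Var}}\,D_{s+1}=2\kappa D_s+O(s^2\gamma_s).$$
Each higher cumulant of $D_{s+1}$ is $O(s^2)$, so its $k$-th central absolute moment is at most $C_ks^k$.

Now
$$\zeta=\frac1{\kappa\sqrt{2a\tau_{s+1}}}\Big(\frac{D_s}{s^2}-\frac{D_{s+1}}{(s+1)^2}+O\Big(\frac{\log s}{s^2}\Big)\Big),$$
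where the error is deterministic. Also $D_s=a\kappa s^2\big(1+O(\gamma_s+|\xi_s|\ell^{-1/2})\big)$. The first three claims follow.

In Case II, (3), (10) and (12) give $\widehat{\operatorname{Cov}}(D_{s+1},D_{s+1}')=O(s^2\chi_s)$. They also give the last claim, because
$$\Lambda_s(f_1+f_2)-\Lambda_s(f_1)-\Lambda_s(f_2)=\int_0^1\!\!\int_0^1\Lambda_s''(u_1f_1+u_2f_2)[f_1,f_2]\,du_1\,du_2.\qquad∎$$

### Test functions

Let
$$\phi(u)=ue^{-u^2/2},\qquad \psi(u)=(1+u^2)^{-4},\qquad \mathcal Lh=\tfrac12h''+\tfrac u2h'+h.$$
Direct calculation gives
$$\mathcal L\phi=0,\qquad \mathcal L\psi+\psi=\Big(\frac{40u^2}{(1+u^2)^2}-2\Big)\psi.$$
The last expression is negative for $|u|\le\frac15$ and for $|u|\ge5$. Hence
$$\mathcal L\psi+\psi\le C\phi_+\quad\text{on }[-\tfrac15,\infty).\tag{13}$$

Put
$$\eta_s=\ell_s^{-1/10},\qquad F_s^\pm=\phi\pm\eta_s\psi,\qquad B_s=\frac{(F_s^+(\xi_s))_+}{\tau_s},\qquad B_s^-=\frac{F_s^-(\xi_s)}{\tau_s}.$$
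Both $B_s$ and $|B_s^-|$ are at most $C/\tau_s\le Cs^2$. Since $s_0$ is large,
$$F_s^+(u)\ge\max\big(\phi_+(u),\tfrac12\eta_s\psi(u)\big)\ \text{ if }u\ge-4\ell_s^{-2/5},\qquad F_s^-(u)\le0\ \text{ if }u\le\ell_s^{-2/5}.\tag{14}$$
Finally, let $\rho_s=\ell_s^{-11/10}+\gamma_s\ell_s^{-3/10}$. Then $\sum_{s=s_0}^L\rho_s\le Cs_0^{-1/10}$.

**Lemma 9.** In Case I,
$$\widehat{\mathbb E}B_{s+1}\le(1+C\rho_s)B_s,\qquad \widehat{\mathbb E}B_{s+1}^-\ge B_s^--C\rho_sB_s,\tag{15}$$
$$\widehat{\mathbb E}\psi(\xi_{s+1})\le e^{1/10}\psi(\xi_s),\qquad \widehat{\mathbb E}\psi(\xi_{s+1})^2\le C\psi(\xi_s)^2.\tag{16}$$
In Case II,
$$\widehat{\mathbb E}[B_{s+1}B_{s+1}']\le(1+C\rho_s+C\chi_s)B_sB_s'.\tag{17}$$

*Proof.* For $h\in\{\phi,\psi\}$ and $0\le k\le3$, we have $|h^{(k)}(u)|\le C\psi(u)(1+|u|)^{-k}$. Also $\psi(u+w)\le C\psi(u)(1+|w|)^8$. Expand $h(\lambda\xi_s+\zeta)$ to second order in $\zeta$, and then in $\lambda-1$. By Lemma 8, in both cases,
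$$\lambda^2\widehat{\mathbb E}h(\xi_{s+1})=h(\xi_s)+\frac1\ell\mathcal Lh(\xi_s)+O\big(\varepsilon\psi(\xi_s)\big).\tag{18}$$
This and the bound on $\psi(u+w)$ give (16).

Since $\eta_{s+1}\le(1+1/\ell)\eta_s$, we get from (13) and (18) that
$$\lambda^2\eta_{s+1}\widehat{\mathbb E}\psi(\xi_{s+1})\le\eta_s\psi(\xi_s)+\frac{C\eta_s}\ell\phi_+(\xi_s)+C\varepsilon\psi(\xi_s).$$
Combine this with (18) for $\phi$. By (14) and the inequality $\eta_s/\ell+\varepsilon/\eta_s^2\le\rho_s+\chi_s$, we obtain
$$\pm\Big(\lambda^2\widehat{\mathbb E}F_{s+1}^\pm(\xi_{s+1})-F_s^\pm(\xi_s)\Big)\le C(\rho_s+\chi_s)F_s^+(\xi_s).\tag{19}$$

By (14), $F_{s+1}^+(\xi_{s+1})<0$ forces $|\zeta|\ge\ell^{-2/5}$. By Lemma 8, this event has probability at most $C_k\ell^{-k}$ for every $k$. So the negative part of $F_{s+1}^+(\xi_{s+1})$ has $L^2$ norm at most $C\ell^{-2}\psi(\xi_s)$. We may therefore replace $F_{s+1}^+$ by its positive part in (19). This proves (15), and shows that $\widehat{\mathbb E}B_{s+1}\le(1+C\rho_s+C\chi_s)B_s$ in Case II.

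Finally, first-order expansion gives
$$\tau_{s+1}B_{s+1}=F_{s+1}^+(\lambda\xi_s)+\frac{dF_{s+1}^+}{du}(\lambda\xi_s)\,\zeta+\text{remainder},$$
where the remainder has $L^2$ norm at most $C\psi(\xi_s)/\ell$. The same holds at $x'$. By Lemma 8 and (14),
$$\big|\widehat{\operatorname{Cov}}(B_{s+1},B_{s+1}')\big|\le C\varepsilon\tau_s^{-2}\psi(\xi_s)\psi(\xi_s')\le C\varepsilon\eta_s^{-2}B_sB_s'.$$
This proves (17). ∎

### The ballot estimate

Define the events
$$\mathcal U_s(x)=\bigcap_{i=s_0}^s\{\xi_i\ge-\ell_i^{-2/5}\},\qquad \mathcal G_s(x)=\bigcap_{i=s_0}^s\big(\{\xi_i\ge\ell_i^{-2/5}\}\cap\mathcal R_i\big),\qquad \mathcal A_x=\mathcal G_L\cap\{\xi_L\le s_0\}.$$

**Proposition 10.**

(a) For $s_0\le s\le L$, we have $\mathbb Q_x[B_s;\mathcal U_s]\le Cs_0$ and $\mathbb Q_x[\psi(\xi_s);\mathcal U_s]\le C\ell_s^3/s^2$.

(b) If $\xi_{s_0}(x)\in[1,2]$, then $\mathbb Q_x(\mathcal A_x)\ge cL^{-2}$.

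*Proof.* (a) Let $u_s=\mathbb Q_x[B_s;\mathcal U_s]$. Then $u_{s_0}\le Cs_0$. By (9) and (15),
$$u_{s+1}\le(1+C\rho_s)u_s+Cs^2e^{-s^{1/10}}.$$
So $u_s\le Cs_0$. The second bound follows from (14) and $s_0\le2\ell_s$.

(b) Let $u_s^-=\mathbb Q_x[B_s^-;\mathcal G_s]$. Then $u_{s_0}^-\ge cs_0$. By (14), imposing the barrier at scale $s+1$ removes only nonpositive values of $B_{s+1}^-$. So (9) and (15) give
$$u_{s+1}^-\ge u_s^--C\rho_su_s-Cs^2e^{-s^{1/10}}.$$
Thus $u_L^-\ge cs_0-Cs_0^{9/10}-C\ge1$. Since $\eta_L\ge s_0^{-1/10}$, we have $F_L^-(u)\le0$ for $u>s_0$. Therefore $1\le u_L^-\le CL^2\,\mathbb Q_x(\mathcal A_x)$. ∎

## 5. Lower bounds in Theorems 1 and 2

Fix $s_0$ large enough for Section 4. Put $T=T_{s_0}$ and $H_s=e^{as}s^{2-2a}$.

**Proposition 11.** Start from one particle, and let $L$ be large. With probability at least $c_*e^{-L}$, generation $2t_{s_0}$ has at least $c_*e^L/H_L$ sites that each hold at least $av(L)-C_*L$ particles.

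*Proof.* **Step 1: a good starting configuration.** By the theorems of Kolmogorov and Yaglom, $\mathbb P(|U_{t_{s_0}}|\ge MT)\ge c(M)/T$ for each fixed $M$. Given the family tree, Markov's inequality shows that, with probability at least $\frac12$, at least half of these particles lie within distance $C\sqrt T$ of the origin. Cover that ball by boundedly many balls of radius $\sqrt T$, and take $M$ large. With probability at least $c_*/T$, we then find $\lfloor C_0s_0^2T\rfloor$ particles within distance $\sqrt T$ of some site $x_0$.

By the choice of $C_0$, these particles give $\xi_{s_0}(x_0)\le0$. The empty configuration gives $\xi_{s_0}(x_0)>2$. Deleting one particle changes $\xi_{s_0}(x_0)$ by $O(1/T)$. So some subconfiguration $\mu$ satisfies (7) and has $\xi_{s_0}(x_0)\in[\frac54,\frac74]$.

By the gradient bound in (1), $\xi_{s_0}(x)\in[1,2]$ for all $x$ in a lattice ball $\mathcal X$ about $x_0$ of radius $c_*\sqrt T\le\sqrt T/2$. We discard all particles outside $\mu$, which can only lower occupation numbers.

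On $\mathcal A_x$ we have $|Z_L(x)-av(L)|\le C_*L$. It therefore suffices to show that $N=\sum_{x\in\mathcal X}\mathbf 1_{\mathcal A_x}$ is at least $c_*e^L/H_L$ with $\mathbb P_\mu$-probability at least $c_*$.

**Step 2: first moment.** By (8), on $\mathcal A_x$,
$$|Y_L(x)-a(L-2\log L)|\le C_*.\tag{20}$$
Since $Y_{s_0}\ge0$, Proposition 10(b) gives $\mathbb P_\mu(\mathcal A_x)\ge c_*/H_L$. Hence $\mathbb E_\mu N\ge c_*e^L/H_L$.

**Step 3: second moment.** Let $W_s(x)=e^{Y_s}B_s\mathbf 1_{\mathcal G_s}$. We have three bounds:
$$W_L\ge c_*H_L\ \text{ on }\mathcal A_x,\qquad \mathbb E_\mu W_s\le C_*,\qquad W_s\le CH_se^{-c\ell_s^{1/10}}.$$
The first follows from (14) and (20). The second follows from Proposition 10(a) and $Y_{s_0}\le C_*$. For the third, (8) and (10) give $Y_s\le a(s-2\log s)-c\ell_s^{1/10}+C$ on $\mathcal G_s$.

For $x,x'\in\mathcal X$, let $k\in[s_0,L]$ be the largest scale with $|x-x'|\le\sqrt{T_k}$. Then $\sum_{s=k}^{L-1}\chi_s\le C$. By Lemma 8 and (17),
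$$\mathbb E_\mu[W_{s+1}W_{s+1}'\mid\mathcal F_s]\le e^{C(\rho_s+\chi_s)}W_sW_s'.$$
Iterating from $k$ to $L$ gives
$$\mathbb P_\mu(\mathcal A_x\cap\mathcal A_{x'})\le C_*H_L^{-2}\,\mathbb E_\mu[W_kW_k']\le C_*H_L^{-2}H_ke^{-c\ell_k^{1/10}}.$$
For given $x$ and $k$, there are at most $CT_k$ choices of $x'$. Moreover $T_kH_k=e^L(k^2e^{-k})^{1-a}\le e^L$. Hence
$$\mathbb E_\mu N^2\le C_*\frac{e^{2L}}{H_L^2}\sum_ke^{-c\ell_k^{1/10}}\le C_*\frac{e^{2L}}{H_L^2}.$$
The Paley–Zygmund inequality finishes the proof. ∎

Now fix $\delta\in(0,\frac14)$, and put $L=\lfloor\log(\delta n)\rfloor$ and $n'=n-2t_{s_0}\ge n/2$. Each particle of generation $n'$ independently produces the event of Proposition 11 with probability at least $c_*/(\delta n)$. The $\mathbb P^{(n)}$-probability that none does is at most
$$\frac{\mathbb P(|U_{n'}|>0)}{\mathbb P(|U_n|>0)}\;\mathbb E^{(n')}\exp\Big(-\frac{c_*|U_{n'}|}{\delta n}\Big).$$
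By the theorems of Kolmogorov and Yaglom, the limit superior of this is at most $C_*\delta$, where $C_*$ does not depend on $\delta$.

Take $a=1$. The number of sites in Proposition 11 is positive, so it is at least one. Since $v(L)=v(\log n)+O_\delta(\log n)$ and $\delta$ is arbitrary, this proves the lower bound in Theorem 1.

For Theorem 2, apply the same argument with $a'\in(a,1)$ in place of $a$. It gives $n^{1-a'+o(1)}$ sites holding at least $a\kappa(\log n)^2$ particles. Let $\delta\downarrow0$, and then $a'\downarrow a$.

## 6. Upper bounds in Theorems 1 and 2

We use Section 4 with $a=1$. Fix $K\ge1$, and then take $s_0$ large in terms of $K$. Put
$$L=s_0+\lfloor\log n\rfloor-1,\qquad T=T_{s_0}\in(n/e^2,n/e],\qquad \mathcal X=[-K\sqrt T,K\sqrt T]^2\cap\mathbb Z^2.$$

We first show that
$$\mathbb P^{(n)}\big(|U_{n-t_{s_0}}|>KT,\text{ or generation }n\text{ has a particle outside }\mathcal X\big)\le C/K.\tag{21}$$
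The first event is handled by Markov's inequality and Kolmogorov's estimate.

For the second, let $k_j=\lfloor n2^{-j}\rfloor$. Suppose that a particle of generation $n$ lies outside $\mathcal X$. Then for some $j\ge1$, its ancestral line moved more than $cK\sqrt n\,2^{-j/4}$ between generations $n-k_{j-1}$ and $n-k_j$. Consider the particles of generation $n-k_j$ that made such a move and have descendants at time $n$. By Hoeffding's inequality and Kolmogorov's estimate, their expected number is at most $C2^jn^{-1}\exp(-cK^22^{j/2})$. Summing over $j$ proves (21).

If $|\mu|\le KT$, then (7) holds. Moreover, for every $x$, we have $Y_{s_0}(x)\le CK/s_0\le1$, and $\mathcal U_{s_0}(x)$ holds.

**Proposition 12.** If $|\mu|\le KT$ and $n$ is large, then
$$\mathbb P_\mu\big(\mathcal U_L(x)\text{ fails for some }x\in\mathcal X\big)\le CK^2e^{-s_0}.$$

*Proof.* Put $X_s=(D_s-v(s))/(\kappa s)=-\sqrt{2\ell_s}\,\xi_s$. Let $\mathcal E_s$ be the event that $s>s_0$ is the first scale at which $\mathcal U_s(x)$ fails for some $x\in\mathcal X$.

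**Step 1: one crossing gives many high sites.** Let $\Gamma(x;R)$ be $\sqrt{T_s}$ times the maximum of $|X_s(y)-X_s(y')|$ over adjacent sites $y,y'$ within sup-distance $R\sqrt{T_s}$ of $x$. Write $\Gamma(x)=\Gamma(x;2)$.

On $\mathcal E_s$, some $x_0\in\mathcal X$ has $X_s(x_0)>\sqrt2\,\ell_s^{1/10}$. Let $r=\sqrt{T_s}/(1+\Gamma(x_0;1))$. At least $r^2$ sites $x\in\mathcal X$ satisfy $|x-x_0|_\infty\le r$. Each of them has $X_s(x)\ge X_s(x_0)-2\ge\ell_s^{1/10}$ and $\Gamma(x)\ge\Gamma(x_0;1)$. Therefore
$$\mathbf 1_{\mathcal E_s}\le\frac1{T_s}\sum_{x\in\mathcal X}(1+\Gamma(x))^2\,\mathbf 1_{\mathcal U_{s-1}(x)}\,\mathbf 1_{\{X_s(x)\ge\ell_s^{1/10}\}}.$$

When $X_s\ge\ell_s^{1/10}$, the estimates (8) and $|\xi_s|\le X_s$ give
$$e^{-m_sD_s}\le Cs^2e^{-s}e^{-X_s/2}\le Cs^2e^{-s}e^{-\ell_s^{1/10}/4}\psi(\xi_s).$$
Change measure to $\mathbb Q_x$, and use $|\mathcal X|/T_s\le CK^2e^{s-s_0}$. We obtain
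$$\mathbb P_\mu(\mathcal E_s)\le CK^2e^{-s_0}e^{-\ell_s^{1/10}/4}s^2\sup_xJ_s(x),$$
where
$$J_s(x)=\mathbb Q_x\big[e^{-\langle Z_s,r_s^x\rangle}(1+\Gamma(x))^2\psi(\xi_s);\ \mathcal U_{s-1}\big].$$
It remains to prove that
$$J_s(x)\le C\ell_s^4/s^2,\tag{22}$$
since summing over $s$ then gives the proposition.

**Step 2: reduction to linear functionals.** Write $t_s=t'+t''$ with $t'=\lfloor t_s/2\rfloor$. For a lattice unit vector $\mathbf e$,
$$D_s(x+u+\mathbf e)-D_s(x+u)=\sum_yp_{t'}(y-u)\,\big\langle Z_s,(p_{t''}^{y+\mathbf e}-p_{t''}^y)^x\big\rangle.$$
For $|u|_\infty\le2\sqrt{T_s}$, the bound (1) gives
$$p_{t'}(y-u)\le CT_s^{-1}e^{-2|y|/\sqrt{T_s}},\qquad \|p_{t''}^{y+\mathbf e}-p_{t''}^y\|_s\le CT_s^{-1/2}e^{|y|/\sqrt{T_s}}.$$
Hence there is a deterministic probability measure $\Pi$ on $\mathcal W_s$ such that
$$\Gamma(x)\le\frac Cs\int|\langle Z_s,w^x\rangle|\,\Pi(dw).\tag{23}$$
By Lemma 7 and (8),
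$$\|\Gamma(x)\|_{L^8(\mathbb Q_x)}\le Cs,\qquad \|e^{-\langle Z_s,r_s^x\rangle}\|_{L^4(\mathbb Q_x)}\le C.\tag{24}$$
So $J_s(x)\le Cs^2$. This proves (22) for $s\le L/2$, where $\ell_s\ge s/2$.

**Step 3: the scales $s>L/2$.** Let $j=\lceil L/4\rceil$ and $\mathcal S=\mathcal U_{s-1}\cap\mathcal R_j\cap\dots\cap\mathcal R_{s-1}$. By Lemma 7, outside an event of $\mathbb Q_x$-probability at most $CLe^{-cL^{1/10}}$, all of $\mathcal R_j,\dots,\mathcal R_{s-1}$ hold and $|\langle Z_s,r_s^x\rangle|\le C$. By (24) and Hölder's inequality, the exceptional event contributes at most $L^{-2}$ to $J_s(x)$.

By (16) and Proposition 10(a), $\mathbb Q_x[\psi(\xi_s);\mathcal S]\le C\ell_s^3/s^2$. In view of (23), it now suffices to show that
$$\mathbb Q_x\big[\langle Z_s,w^x\rangle^2\psi(\xi_s);\mathcal S\big]\le C\ell_s^3\qquad\text{for all }w\in\mathcal W_s.\tag{25}$$

Put $w_i=P_{i,s}w$, so that $\|w_i\|_i\le Ce^{-(s-i)/4}$. Decompose
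$$\langle Z_s,w^x\rangle=\langle Z_j,w_j^x\rangle+\sum_{i=j}^{s-1}\Delta_i,\qquad \Delta_i=\langle Z_{i+1},w_{i+1}^x\rangle-\langle Z_i,w_i^x\rangle.$$
On $\mathcal S$, (10) bounds the first term in absolute value by $CL^2e^{-L/20}\le1$.

Suppose that $x$ is admissible at scale $i$. By (3), (10) and (11), the conditional mean of $\Delta_i$ is $O(i\|w_{i+1}\|_{i+1})$. For $k\ge2$, its $k$-th conditional cumulant is $O(i^2\|w_{i+1}\|_{i+1}^k)$. Hence $\mathbb Q_x[\Delta_i^4\mid\mathcal F_i]\le Ci^4e^{-(s-i)}$.

Apply the first bound in (16) at scales $s-1,\dots,i+1$. At scale $i$, apply the Cauchy–Schwarz inequality and the second bound in (16). This gives
$$\mathbb Q_x[\Delta_i^2\psi(\xi_s);\mathcal S]\le Ce^{(s-i)/10}\,i^2e^{-(s-i)/2}\,\mathbb Q_x[\psi(\xi_i);\mathcal U_i]\le Ce^{-2(s-i)/5}\ell_i^3.$$
Since $\ell_i\le\ell_s+s-i$, Minkowski's inequality gives (25), and hence (22). ∎

On $\mathcal U_L(x)$ we have $Z_L(x)\le v(L)+C_*L\le v(\log n)+C_*\log n$. Apply the Markov property at time $n-t_{s_0}$, and note that $\mathbb P(|U_{n-t_{s_0}}|>0)\le C\,\mathbb P(|U_n|>0)$. By (21) and Proposition 12,
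$$\limsup_{n\to\infty}\mathbb P^{(n)}\big(V_n>v(\log n)+C_*\log n\big)\le\frac CK+CK^2e^{-s_0}.$$
Take $K$ large, and then $s_0$ large. This completes the proof of Theorem 1.

For Theorem 2, let $0<a<1$ and $|\mu|\le KT$. Then $\mathbb E_\mu e^{\theta Z_L(x)}=e^{Y_{s_0}(x)}\le e$, so
$$\mathbb E_\mu\#\{x\in\mathcal X:Z_L(x)\ge a\kappa(\log n)^2\}\le e\,|\mathcal X|\,e^{-\theta a\kappa(\log n)^2}=n^{1-a+o(1)}.$$
Markov's inequality and (21) give the upper bound in the same way. ∎

## 7. Proof of Theorem 3

Let $d\ge3$ and $G_t^z(y)=\mathbb E_y(1+z)^{U_t(0)}-1$. Write $\Psi(w)=w(1+R(w))$. The power series $R$ has nonnegative coefficients, with $R(0)=0$ and $R'(0)=\sigma^2/2$. Let $(S_j)$ be the random walk with step law $p$. Iterating (2) gives
$$G_t^z(y)=z\,\mathbb E_y\Big[\mathbf 1_{\{S_t=0\}}\prod_{j=0}^{t-1}\big(1+R(PG_{t-1-j}^z(S_j))\big)\Big].\tag{26}$$
Since $\sum_t\|p_t\|_\infty<\infty$, induction gives $G_t^z\le2zp_t$ for small $z$. So $z_*>0$.

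Let $c_1\in(0,1)$ be $p(0)^2$ times the probability of having at least two children. Considering a full binary tree that stays at the origin gives
$$\mathbb P(U_i(0)\ge2^i)\ge c_1^{2^i}.\tag{27}$$
So $z_*<\infty$.

**Upper bound.** Let $0<z<z'<z_*$ and $u_t=G_t^{z'}$. The functions $u_t$ are uniformly bounded, and $u_{t+1}=\Psi(Pu_t)$. Hence $cw\le R(w)\le Cw$ whenever $0\le w\le Pu_t(y)$.

Suppose that for some $\beta\in(0,1)$ and some summable nonnegative sequence $(\delta_j)$,
$$1+R(PG_j^z)\le(1+\delta_j)\big(1+R(Pu_j)\big)^\beta\quad\text{for all }j.\tag{28}$$
Then (26) and Hölder's inequality give $G_t^z\le Cp_t^{1-\beta}u_t^\beta$. We use this twice.

First, convexity gives $G_j^z\le(z/z')u_j$, and so $R(PG_j^z)\le(z/z')R(Pu_j)$. Since $R(Pu_j)$ is bounded, (28) holds with $\delta_j=0$ and some $\beta<1$. By Young's inequality, $G_t^z\le\epsilon u_t+C_\epsilon p_t$ for every $\epsilon>0$.

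Second, this last bound gives
$$1+R(PG_j^z)\le\big(1+C_\epsilon(j+1)^{-d/2}\big)(1+C\epsilon Pu_j).$$
For small $\epsilon$, (28) therefore holds with $\beta=\frac14$. Thus $\|G_t^z\|_\infty\le C(t+1)^{-9/8}$, which is summable. Now (26) gives $G_t^z\le Cp_t$.

By Markov's inequality and Kolmogorov's estimate,
$$\mathbb P^{(n)}(V_n\ge k)\le\frac{Cn}{(1+z)^k-1}.$$
Letting $z\uparrow z_*$ proves the upper bound.

**Lower bound.** Let $z>z_*$. There are $t$, $y$ and $j\ge1$ such that
$$\mathbb P(U_t(y)\ge j)\ge c_1^{-2}(1+z)^{-j}.$$
Otherwise $G_t^{z'}$ would be uniformly bounded for every $z'<z$, contrary to the definition of $z_*$.

For $h\ge1$, let $i=\lceil\log_2h\rceil$. By (27), with probability at least $c_1^{2h}$ there are at least $h$ particles at the origin at time $i$. Their descendants are independent, so
$$\mathbb P(U_{t+i}(y)\ge hj)\ge(1+z)^{-hj}.$$
Choose $h=\lfloor(1-\epsilon)\log n/(j\log(1+z))\rfloor$. Then the right side is at least $n^{-1+\epsilon}$.

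By the theorems of Kolmogorov and Yaglom, generation $n-t-i$ has at least $n^{1-\epsilon/2}$ particles with $\mathbb P^{(n)}$-probability tending to one. The probability that this many independent trials all fail is at most $\exp(-n^{\epsilon/2})=o(1/n)$. Hence $\mathbb P^{(n)}(V_n\ge hj)\to1$. Let $\epsilon\downarrow0$ and $z\downarrow z_*$. ∎
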